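\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bfe}{\boldsymbol E}
\newcommand{\bfp}{\boldsymbol P}
\newcommand{\g}{\mathcal G}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1}. \itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\textbf{#1}. }{\hfill$\dashv$\par\medskip}

\begin{document}
\title{\textbf{Cluster Subequivalence Relations at the Uniqueness Threshold}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\Gamma$ be an infinite, finitely generated group. A \emph{generating set} will always be finite and symmetric and will not contain $1$. For such a set $Q$, let $\g_Q=\langle\Gamma,\bfe_Q\rangle$ be the Cayley graph, whose edges are the pairs $\{\gamma,\gamma q\}$ with $q\in Q$. In \emph{Bernoulli bond percolation} $\bfp_p$, each edge is independently \emph{open} with probability $p$ and \emph{closed} otherwise. The connected components of the open subgraph are the \emph{clusters}. The number of infinite clusters is almost surely a constant, equal to $0$, $1$ or $\infty$ (Newman-Schulman \cite{NS}). The \emph{uniqueness threshold} is
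\[
p_u(Q)=\inf\{p:\text{there is exactly one infinite cluster, $\bfp_p$-a.s.}\}.
\]

The clusters define a subequivalence relation of the orbit equivalence relation of a Bernoulli shift. Ioana-Kechris-Tsankov \cite{IKT} study a subequivalence relation through an associated positive-definite function, which in this case is the two-point function
\[
\varphi^Q_p(\gamma)=\bfp_p(1\text{ and }\gamma\text{ are in the same cluster}).
\]
There is a unique infinite cluster exactly when $\inf_\gamma\varphi^Q_p(\gamma)>0$ (Lyons-Schramm \cite{LS}). If $\Gamma$ has property (T), this global condition follows once the function is large enough on the generators, and it is shown in \cite[Section 5]{IKT} that the criterion improves when the generating set is enlarged. We prove here that, for cluster relations and suitably enlarged generating sets, a passage from the generators to the whole group is possible without property (T).

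We apply this to the problem, going back to Benjamini-Schramm \cite{BS1}, of determining the number of infinite clusters \emph{at} $p_u$; see also H\"aggstr\"om-Jonasson \cite{HJ}. Trivially there is just one if $p_u=1$. There is also just one for planar, non-amenable Cayley graphs with one end (Benjamini-Schramm \cite{BS2}). There are infinitely many for groups with property (T) (\cite{LS}), for non-amenable products of infinite groups (Schonmann \cite{S}, Peres \cite{P}, Gaboriau--Tucker-Drob \cite{GT}), and for non-amenable groups with an amenable wq-normal subgroup of exponential growth (Hutchcroft-Pan \cite{HP}). Each of these non-uniqueness results depends on some special structure in the group. In Section 4 we show that no such structure is needed if one may choose the generators.

\begin{stmt}{Theorem 1}
For an infinite, finitely generated group $\Gamma$, the following are equivalent:

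(i) There is a generating set $Q$ such that percolation on $\g_Q$ has infinitely many infinite clusters at $p_u(Q)$, almost surely.

(ii) $\Gamma$ is non-amenable and $p_u(S)<1$ for some generating set $S$.

\noindent In particular, (i) holds for every non-amenable, finitely presented group with one end.
\end{stmt}

It has been an open question whether the number of infinite clusters at $p_u$ is determined by the group or can depend on the generating set; see the introduction of \cite{HP}. We find that it does depend on the generating set, already for surface groups.

\begin{stmt}{Theorem 2}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\geq2$. Let $S$ be its standard generating set and $Q_R$ the set of non-identity elements of $S$-length at most $R$. Almost surely, percolation at the uniqueness threshold has exactly one infinite cluster on $\g_S$, and infinitely many on $\g_{Q_R}$ for every sufficiently large $R$.
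\end{stmt}

{\bf Remark.} The assertion about $\g_S$ is the theorem of \cite{BS2}; the new part concerns $Q_R$. It follows that uniqueness at $p_u$ is not a quasi-isometry invariant of transitive graphs. Hutchcroft and Pan suggested that dependence on the generators might occur, by analogy with a result of Pete-Tim\'ar \cite{PT} on the free uniform spanning forest. They also observed that, in the non-amenable examples understood so far, uniqueness at $p_u$ holds exactly when the first $\ell^2$-Betti number is positive. That number is $2g-2$ for the group in Theorem 2, so the pattern does not persist. Their conjecture characterizing ``obstacles to uniqueness'' concerns all Cayley graphs at once, and we do not decide it.

\medskip
These theorems come from a jump in the path of positive-definite functions $p\mapsto\varphi^Q_p$. The jump can be produced even when $p_u=1$, for instance in a non-abelian free group, and this gives a characterization of amenability.

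\begin{stmt}{Theorem 3}
An infinite, finitely generated group $\Gamma$ is amenable iff, for every generating set $Q$ and every $\gamma\in\Gamma$, the function $p\mapsto\varphi^Q_p(\gamma)$ is continuous on $[0,1]$.
\end{stmt}

For the proofs we fix a generating set $S$ and percolate on $\g_Q$ for a much larger set $Q$, constructed in Section 1. The \emph{wall} is the set of edges of $\g_S$ whose endpoints lie in different clusters. Its density is given by the numbers $1-\varphi^Q_p(s)$, $s\in S$. In Section 3 we show that large pieces of the wall with small boundary are very unlikely, since they force many edges of $\g_Q$ to be closed. An infinite piece of the wall therefore contains a uniformly non-amenable set, and by Section 2 such a set cannot be sparse. So, as $p$ increases, the infinite pieces disappear abruptly. Once they are gone, $\varphi^Q_p$ dominates the two-point function of a percolation on $\g_S$ with parameter close to $1$.

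\medskip
{\bf Remark.} Several ingredients are adapted from earlier work. Generating sets of small spectral radius were used by Pak--Smirnova-Nagnibeda \cite{PS} to obtain a phase with infinitely many infinite clusters. (Such a phase on every non-amenable Cayley graph is the subject of the recent preprint \cite{O}, which we do not use.) Our choice of generators uses a device of Thom \cite{T}. The idea of Section 2 is that of the entropy support maps of Fr\k{a}czyk \cite{F}, who used them to study sparse factors of Bernoulli shifts and to quantify a theorem of Chifan-Ioana \cite{CI}. The addition of independent noise in 3.4 comes from Liggett-Schonmann-Stacey \cite{LSS} (see also Ray-Spinka \cite{RS}), and the cores in 3.5 come from Vir\'ag \cite{V}. We prove all the versions that we need.

\section{Clusters and positive-definite functions}

{\bf (A)} Fix $\Gamma$ and a generating set $S$, and put $d=|S|\geq 2$. Distances in $\Gamma$ are always measured in $\g_S$. We call the edges of $\g_S$ \emph{short} and write $e_s=\{1,s\}$ for $s\in S$. Let $Q$ be a second generating set. The edges of $\g_Q$ are called \emph{long}, and it is these that will be open or closed. The group acts on both graphs by left translation.

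Let $I=\Gamma\times\bbN$, with $\Gamma$ acting by left translation on the first coordinate. Let $X=\{0,1\}^I$, with the shift action and the fair coin tossing measure $\mu$. From the bits $(x_{(\gamma,n)})_{n\in\bbN}$, form independent uniform variables $t_{\gamma,q}\in[0,1]$, $q\in Q$, using the same rule at each $\gamma$. Label the long edge $\{\gamma,\gamma q\}$ by the fractional part of $t_{\gamma,q}+t_{\gamma q,q^{-1}}$. The labels are independent and uniform, and depend equivariantly on $x$. So
\[
\omega_p(x)=\{f\in\bfe_Q:\text{the label of $f$ is}<p\}
\]
has law $\bfp_p$. Note that $\omega_p=\bigcup_{p'<p}\omega_{p'}$.

The \emph{cluster subequivalence relation} $E_p$ consists of the pairs $(x,\gamma^{-1}\cdot x)$ such that $1$ and $\gamma$ lie in the same cluster of $\omega_p(x)$. The function attached to it in \cite{IKT} is
\[
\varphi_{E_p}(\gamma)=\mu(\{x:\gamma\cdot x\,E_p\,x\})=\varphi^Q_p(\gamma).
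\]

\begin{stmt}{Theorem 1.1 (Lyons-Schramm)}
For every generating set $Q$ and every $p$, there is a unique infinite cluster $\bfp_p$-a.s.\ iff $\inf_\gamma\varphi^Q_p(\gamma)>0$.
\end{stmt}

The forward direction follows from Harris' inequality. The converse is \cite[Theorem 4.1]{LS}; in \cite[Section 4, {\bf (C)}]{IKT} it is derived from a finite index theorem for subequivalence relations. Since $\varphi^Q_p$ increases with $p$, uniqueness at $p$ implies uniqueness at all larger parameters.

\medskip
{\bf (B)} Let $\lambda$ be the regular representation of $\Gamma$. For finite $P\subseteq\Gamma$, put $\Vert P\Vert=\Vert\sum_{\gamma\in P}\lambda(\gamma)\Vert$. Then $\Vert Q\Vert\geq1$ is the norm of the adjacency operator of $\g_Q$. Let $R$ be the largest $S$-length of an element of $Q$, and let
\[
m=\min_{s\in S}|Q\cap sQ|,\qquad \sigma(Q)=\frac{m}{R\,\Vert Q\Vert}.
\]
The two endpoints of a short edge have at least $m$ common neighbors in $\g_Q$. Our results will apply whenever $\sigma(Q)$ is large.

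\begin{stmt}{Proposition 1.2}
Suppose that $\Gamma$ is non-amenable.

(i) There are generating sets $Q$ with $\sigma(Q)$ arbitrarily large.

(ii) If $\Gamma$ is hyperbolic and $Q_R$ is the set of non-identity elements of $S$-length at most $R$, then $\sigma(Q_R)\to\infty$ as $R\to\infty$.
\end{stmt}

\begin{pf}
(i) Let $T=S\cup\{1\}$ and let $\nu$ be the uniform measure on $T$. By Kesten's theorem, $\rho=\Vert\lambda(\nu)\Vert<1$. For $k\geq1$, the support of $\nu^{*k}$ is partitioned by the symmetric sets
\[
P_j=\{\gamma:(d+1)^{-j}\leq\nu^{*k}(\gamma)<(d+1)^{1-j}\},\quad 0\leq j\leq k.
\]
Choose $P=P_j$ with $\nu^{*k}(P)\geq\frac1{k+1}$, so that $(d+1)^{1-j}|P|\geq\frac1{k+1}$. The norm of convolution by a non-negative function is monotone in the function, so also $(d+1)^{-j}\Vert P\Vert\leq\rho^k$. Therefore
\[
1\leq\Vert P\Vert\leq(d+1)(k+1)\rho^k|P|.
\]
In particular $|P|\geq4$ when $k$ is large.

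Put $Q=(TP\cup PT\cup S)\setminus\{1\}$. This is a generating set with $R\leq k+1$ and $\Vert Q\Vert\leq3(d+1)\Vert P\Vert$. Since $Q\cap sQ\supseteq P\setminus\{1,s\}$, we have $m\geq|P|/2$ for large $k$. Hence
\[
\sigma(Q)\geq\frac{1}{6(d+1)^2(k+1)^2\rho^k},
\]
which tends to infinity with $k$.

(ii) Let $b_R$ be the cardinality of a ball of radius $R$. It grows exponentially, because $\Gamma$ is non-amenable. The set $Q_R\cap sQ_R$ contains every element of length at most $R-1$ other than $1$ and $s$, so $m\geq b_R/(d+1)-2$. Hyperbolic groups have the rapid decay property (see de la Harpe \cite{H}): there are $C,a>0$ such that $\Vert\lambda(h)\Vert\leq CR^a\Vert h\Vert_2$ whenever $h$ is supported on elements of length at most $R$, $R\geq 1$. Thus $\Vert Q_R\Vert\leq CR^a\sqrt{b_R}$, and the conclusion follows.
\end{pf}

\section{Sparse factors of a Bernoulli shift}

Consider a $\Gamma$-invariant graph whose \emph{vertices} are the short edges and whose degrees are at most $L$. Write $e\sim e'$ for adjacency in this graph. For $A\subseteq U\subseteq\bfe_S$ with $A$ finite, put
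\[
\partial_U(A)=|\{(e,e')\in A\times(U\setminus A):e\sim e'\}|.
\]
A \emph{factor} is a measurable, $\Gamma$-equivariant map $x\mapsto U(x)\subseteq\bfe_S$ on $X$. Its \emph{density} is $\max_{s\in S}\mu(e_s\in U)$.

\begin{stmt}{Proposition 2.1}
Let $U$ be a factor of density $\alpha>0$. Assume that, almost surely, $\partial_U(A)\geq|A|/2$ for all finite $A\subseteq U$. Then $\alpha\geq\exp(-32dL^2)$.
\end{stmt}

{\bf Proof}. Let $\Theta=[0,1]^I$, with product Lebesgue measure and the shift action, and give $I$ counting measure. For Borel $Y\subseteq X$, the indicator $\chi_Y$ acts by multiplication on the real Hilbert space $L^2(X\times\Theta\times I)$. We need the following lemma, in which expressions of the form $0\log(\cdot)$ are read as $0$.

\begin{stmt}{Lemma 2.2}
One can assign to each Borel $Y\subseteq X$ a vector $\xi_Y\in L^2(X\times\Theta\times I)$ so that:

(a) $\xi_{\gamma\cdot Y}(\gamma\cdot x,\gamma\cdot\theta,\gamma\cdot i)=\xi_Y(x,\theta,i)$, and $\chi_Y\xi_Y=\xi_Y$.

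(b) $\frac14\mu(Y)\log\frac1{\mu(Y)}\leq\Vert\xi_Y\Vert^2\leq\frac12\mu(Y)\log\frac1{\mu(Y)}$.

(c) If $Z\subseteq Y$, then $\Vert\chi_Z\xi_Y-\xi_Z\Vert^2\leq\frac12\mu(Z)\log\frac{\mu(Y)}{\mu(Z)}\leq\frac12\mu(Y\setminus Z)$.
\end{stmt}

We first deduce the proposition. Let $h\in\ell^2(U(x))$ be real. Apply the hypothesis to the finite sets $\{h^2>t\}$, integrate over $t>0$, and use Cauchy-Schwarz. This gives
\[
\tfrac12\Vert h\Vert^2\leq\sum_{\{e,e'\}}|h(e)^2-h(e')^2|
\leq\sqrt{2L}\,\Vert h\Vert\Big(\sum_{\{e,e'\}}(h(e)-h(e'))^2\Big)^{1/2},
\]
where the sums run over unordered adjacent pairs in $U(x)$. Thus
\begin{equation}\label{cheeger}
\Vert h\Vert^2\leq4L\sum_{e\in U(x)}\ \sum_{e'\in U(x),\,e'\sim e}(h(e)-h(e'))^2.
\end{equation}

For a short edge $e$, let $X_e=\{x:e\in U(x)\}$ and $\xi_e=\xi_{X_e}$. Define
\begin{align*}
F_1(e,i)&=\int_{X\times\Theta}\xi_e(x,\theta,i)^2,\\
F_2(e,i)&=\sum_{e'\sim e}\int_{(X_e\cap X_{e'})\times\Theta}(\xi_e-\xi_{e'})(x,\theta,i)^2.
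\end{align*}
By (a), both functions are invariant under the diagonal action of $\Gamma$. Each short edge equals $\gamma\cdot e_s$ for exactly two pairs $(\gamma,s)$. So, for $j=1,2$,
\begin{equation}\label{mtp}
\sum_{n\in\bbN}\sum_{e\in\bfe_S}F_j(e,(1,n))=\frac12\sum_{s\in S}\sum_{i\in I}F_j(e_s,i).
\end{equation}
For $j=1$ the right side is finite. Hence, for each $n$ and almost every $(x,\theta)$, the function $h(e)=\xi_e(x,\theta,(1,n))$ is square summable, and it vanishes off $U(x)$. Apply (\ref{cheeger}) to it, integrate, sum over $n$, and use (\ref{mtp}). We obtain
\[
\sum_{s\in S}\Vert\xi_{e_s}\Vert^2\leq4L\sum_{s\in S}\sum_{e'\sim e_s}\Vert\chi_{X_{e_s}\cap X_{e'}}(\xi_{e_s}-\xi_{e'})\Vert^2.
\]
If $Z=X_e\cap X_{e'}$, then by (c) both $\chi_Z\xi_e$ and $\chi_Z\xi_{e'}$ are within $\sqrt{\alpha/2}$ of $\xi_Z$. So each term on the right is at most $2\alpha$. Using (b) on the left, we get
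\[
\tfrac14\alpha\log\tfrac1\alpha\leq8dL^2\alpha,
\]
which is the required bound.

\medskip
\begin{pf}[Proof of Lemma 2.2]
Suppose first that $Y$ is clopen, so that it is determined by a finite set of coordinates $J\subseteq I$. Let $x\in Y$, let $\theta$ have distinct coordinates, and let $y$ be a $\mu$-random point. Define $a_Y(x,\theta,i)$ to be the conditional probability that $y_i=1$, given that $y\in Y$ and that $y_j=x_j$ for all $j\in J$ with $\theta_j<\theta_i$. This number does not depend on the choice of $J$, and it equals $\frac12$ if $i\notin J$. Put $\xi_Y=a_Y-\frac12$ for $x\in Y$, and $\xi_Y=0$ for $x\notin Y$. Then (a) holds.

Write $H(a|b)=a\log\frac ab+(1-a)\log\frac{1-a}{1-b}$. Let $Z\subseteq Y$ be non-empty clopen sets. The relative entropy of $\mu(\cdot|Z)$ with respect to $\mu(\cdot|Y)$ is $\log\frac{\mu(Y)}{\mu(Z)}$. Compute it by the chain rule, revealing the finitely many relevant coordinates in the order given by $\theta$. This yields
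\[
\int_Z\sum_{i\in I}H\big(a_Z(x,\theta,i)\,|\,a_Y(x,\theta,i)\big)\,d\mu(x)=\mu(Z)\log\frac{\mu(Y)}{\mu(Z)}.
\]
Now (c) follows from Pinsker's inequality $H(a|b)\geq2(a-b)^2$ and from $\log t\leq t-1$. For (b), apply the same identity to the pair $Y\subseteq X$. Here $a_X=\frac12$, and $2(a-\frac12)^2\leq H(a|\frac12)\leq4(a-\frac12)^2$.

To pass to Borel sets, take clopen $Z\subseteq Y$ and put $Z'=Y\setminus Z$, $t=\mu(Z')$. Then
\[
\xi_Y-\xi_Z=(\chi_Z\xi_Y-\xi_Z)+(\chi_{Z'}\xi_Y-\xi_{Z'})+\xi_{Z'},
\]
so $\Vert\xi_Y-\xi_Z\Vert\leq\sqrt{t/2}+\sqrt{2t\log(1/t)}$. Comparing two clopen sets with their intersection, we see that $Y\mapsto\xi_Y$ is uniformly continuous for the metric $\mu(Y\triangle Y')$. It therefore extends to the whole measure algebra, and (a)--(c) pass to the limit.
\end{pf}

\section{Walls between clusters}

{\bf (A)} Throughout this section, $0<\epsilon\leq\frac12$ and $Q$ is a generating set with
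\begin{equation}\label{spread}
\sigma(Q)\geq32d\log(24d^{10}/\epsilon^2).
\end{equation}
Let $R,m$ be as in Section 1, {\bf (B)}, and put
\[
p_0=\frac1{4\Vert Q\Vert},\qquad L=d^{5R}.
\]

For distinct short edges, let $e\sim e'$ iff some endpoint of $e$ is within distance $2R$ of some endpoint of $e'$. A ball of radius $2R$ has at most $d^{2R+1}$ points, so the degrees of this graph are at most $2d^{2R+2}\leq L$. A set of short edges is \emph{linked} if it is connected for $\sim$. The \emph{components} of a set of short edges are its maximal linked subsets. At most $L^{2n}$ linked sets of size $n$ contain a given edge, as one sees by walking around a spanning tree.

For each long edge $f$, fix a geodesic $\pi_f\subseteq\bfe_S$ joining its endpoints; its length is at most $R$. We identify a set $u$ of short edges with its indicator function, taking values in $\bbZ/2\bbZ$, and we put
\[
\hat u(f)=|u\cap\pi_f|\bmod2.
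\]
Say that a long edge $f$ \emph{meets} a short edge $e$ if they have an endpoint in common. In that case each edge of $\pi_f$ is equal to $e$ or $\sim$-adjacent to $e$.

Let $\omega\subseteq\bfe_Q$ be a configuration of open edges. Its \emph{wall} is
\[
W(\omega)=\{e\in\bfe_S:\text{the endpoints of $e$ lie in different clusters of }\omega\}.
\]
Call $u\subseteq\bfe_S$ a \emph{solution} for $\omega$ if it satisfies the linear equations
\begin{gather}
\hat u(f)=0,\label{open}\\
\hat u(\{\gamma,\delta\})+\hat u(\{\gamma',\delta\})=u(\{\gamma,\gamma'\}).\label{triangle}
\end{gather}
Here (\ref{open}) is required for all $f\in\omega$. Equation (\ref{triangle}) is required for all short edges $\{\gamma,\gamma'\}$ and all common $\g_Q$-neighbors $\delta$ of $\gamma$ and $\gamma'$.

For example, let $c:\Gamma\to\bbZ/2\bbZ$ be constant on clusters, and let $\nabla c$ be the set of short edges at whose endpoints $c$ differs. Then $\widehat{\nabla c}(\{\gamma,\delta\})=c(\gamma)+c(\delta)$, so $\nabla c$ is a solution contained in $W(\omega)$.

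The short edges occurring in any one equation all have an endpoint within distance $R$ of a single point, so they are pairwise $\sim$-adjacent. Consequently:

\medskip
$(*)$ \emph{If $u$ is a solution, $u\subseteq U\subseteq\bfe_S$, and $A$ is a component of $U$, then $u\cap A$ is a solution.}

\medskip
For finite $B\subseteq u\subseteq\bfe_S$, let $N(u,B)$ be the set of long edges $f$ that meet some edge of $B$ and have $\hat u(f)=1$. Let $A\subseteq\bfe_S$ be finite and non-empty. A \emph{barrier} for $A$ is a set of the form $N=N(u,B)$ such that
\[
B\subseteq u\subseteq A,\qquad |N|\geq\frac{m|A|}{8d}.
\]
The barriers for $A$ do not depend on $\omega$, and there are at most $3^{|A|}$ of them. We say that $A$ is \emph{blocked} in $\omega$ if some barrier for $A$ consists entirely of closed edges.

\begin{stmt}{Lemma 3.1}
For $p\geq p_0$ and every short edge $e$,
\[
\sum_A\sum_N(2/\epsilon)^{|A|}(1-p)^{|N|}\leq\epsilon/2,
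\]
where $A$ ranges over the finite linked sets containing $e$, and $N$ over the barriers for $A$. In particular, $\bfp_p$-a.s., each short edge belongs to only finitely many blocked linked sets.
\end{stmt}

\begin{pf}
By (\ref{spread}),
\[
\frac{pm}{8d}\geq\frac{R\,\sigma(Q)}{32d}\geq\log\frac{24L^2}{\epsilon^2}.
\]
So the sets $A$ of size $n$ contribute at most
\[
L^{2n}\,3^n\Big(\frac2\epsilon\Big)^n\Big(\frac{\epsilon^2}{24L^2}\Big)^n=\Big(\frac\epsilon4\Big)^n.
\]
Sum over $n\geq1$. The last assertion follows from the Borel-Cantelli lemma.
\end{pf}

\begin{stmt}{Lemma 3.2}
Let $W=W(\omega)$. A finite, non-empty set $A\subseteq\bfe_S$ is blocked in $\omega$ in each of the following cases:

(i) $A$ is a union of solutions.

(ii) $A\subseteq W$ and $\partial_W(A)\leq|A|/2$.
\end{stmt}

\begin{pf}
It suffices to find $B\subseteq u\subseteq A$ with $|B|\geq|A|/4$, together with a solution $v\supseteq B$, such that $\hat u(f)=\hat v(f)$ for every long edge $f$ meeting an edge of $B$. Indeed, all edges of $N(u,B)$ are then closed, by (\ref{open}) for $v$. By (\ref{triangle}) for $v$, each $e\in B$ meets at least $m$ edges of $N(u,B)$, one for each common neighbor of its endpoints. A long edge meets at most $2d$ short edges, so
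\[
|N(u,B)|\geq\frac{m|B|}{2d}\geq\frac{m|A|}{8d}.
\]

In case (i), the solutions contained in $A$ form a finite vector space over $\bbZ/2\bbZ$. Evaluation at any $e\in A$ is a non-zero functional on this space, so a uniformly random element has expected size $|A|/2$. Choose an element $v$ with $|v|\geq|A|/2$, and let $B=u=v$.

In case (ii), let $A^\circ$ be the set of $e\in A$ with no $\sim$-neighbor in $W\setminus A$. Then $|A^\circ|\geq|A|/2$. If $c$ is obtained by giving independent fair bits to the clusters, each edge of $W$ belongs to $\nabla c$ with probability $\frac12$. So we can fix $c$ with $|A^\circ\cap\nabla c|\geq|A|/4$. Put
\[
v=\nabla c,\qquad u=v\cap A,\qquad B=v\cap A^\circ.
\]
If $f$ meets an edge of $B$, then $\pi_f\cap W\subseteq A$. Hence $u\cap\pi_f=v\cap\pi_f$, as needed.
\end{pf}

We record one more consequence of 3.1. For $p\geq p_0$, the following holds $\bfp_p$-a.s.:

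\medskip
$(**)$ \emph{Let $\mathcal F$ be a family of finite linked sets such that every non-empty finite union of members of $\mathcal F$ is blocked. Then all components of $\bigcup\mathcal F$ are finite.}

\medskip
\noindent To see this, let $A\subseteq\bigcup\mathcal F$ be a finite linked set containing a given edge $e$. For each edge of $A$, choose a member of $\mathcal F$ containing it. The union of these members is linked and blocked, and it contains $A$. By 3.1, the size of $A$ is therefore bounded in terms of $e$ and $\omega$.

\medskip
{\bf (B)} Let $D(\omega)$ be the union of all \emph{finite} solutions for $\omega$. By $(*)$, it is also the union of all finite linked solutions. Both $W(\omega)$ and $D(\omega)$ decrease as $\omega$ increases. We write $W_p=W(\omega_p)$ and $D_p=D(\omega_p)$.

\begin{stmt}{Lemma 3.3}
Let $e\in W(\omega)$. If an endpoint of $e$ lies in a finite cluster, or if the component of $e$ in $W(\omega)$ is finite, then $e\in D(\omega)$.
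\end{stmt}

\begin{pf}
Let $c$ be the indicator of the cluster of an endpoint of $e$, so that $e\in\nabla c$. If this cluster is finite, then $\nabla c$ is a finite solution. If the component $A$ of $e$ is finite, then $A\cap\nabla c$ is a finite solution, by $(*)$.
\end{pf}

\begin{stmt}{Proposition 3.4}
Let $p\geq p_0$. Almost surely, all components of $D_p$ are finite. Moreover, $\bfe_S\setminus D_p$ stochastically dominates Bernoulli percolation on $\g_S$ with parameter $1-\epsilon$.
\end{stmt}

\begin{pf}
The first assertion follows from 3.2 (i) and $(**)$. Each component is then a finite union of solutions, so it is blocked.

Let $\omega$ have law $\bfp_p$. Let $\eta$ be a random set of short edges, independent of $\omega$, that contains each short edge independently with probability $\epsilon/2$. Write $\bfp$ for the joint law and put $D'=D(\omega)\cup\eta$. Fix a short edge $e$, and let $H$ be an event that prescribes $D'\cap J$ for some finite $J\subseteq\bfe_S\setminus\{e\}$. We will show that
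\begin{equation}\label{cond}
\bfp(H\cap\{e\in D'\})\leq\epsilon\,\bfp(H).
\end{equation}
By revealing the short edges one at a time, one can then couple $D'$ to be a subset of an i.i.d.\ set of density $\epsilon$. This proves the second assertion.

Let $A$ be a finite linked set containing $e$, and let $N$ be a barrier for $A$. Let $H_{A,N}$ be the event that $H$ occurs, $A$ is a component of $D(\omega)$, and all edges of $N$ are closed.

\medskip
{\bf Claim}. \emph{Let $(\omega,\eta)\in H_{A,N}$. If $\omega'$ agrees with $\omega$ outside $N$, then $(\omega',\eta\cup A)\in H$.}

\medskip
Since $N$ is closed in $\omega$, we have $\omega'\supseteq\omega$, and so $D(\omega')\subseteq D(\omega)$. Let $v$ be a finite linked solution for $\omega$ that is not contained in $A$. Then $v$ lies in another component of $D(\omega)$, so none of its edges is equal or adjacent to an edge of $A$. Each $f\in N$ meets an edge of $A$, hence $v\cap\pi_f=\emptyset$. Thus $v$ is also a solution for $\omega'$. It follows that $D(\omega')\setminus A=D(\omega)\setminus A$, and therefore $D(\omega')\cup\eta\cup A=D(\omega)\cup\eta$. This proves the claim.

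\medskip
Let $G$ be the set of pairs obtained from a member of $H_{A,N}$ by changing $\omega$ arbitrarily on $N$ and $\eta$ arbitrarily on $A$. The event $G$ is independent of these finitely many coordinates. Hence
\[
\bfp(H_{A,N})\leq(1-p)^{|N|}\bfp(G),\qquad(\epsilon/2)^{|A|}\bfp(G)\leq\bfp(H),
\]
where the second inequality uses the claim. Up to a null set, the events $H_{A,N}$ cover $H\cap\{e\in D(\omega)\}$. So 3.1 gives
\[
\bfp(H\cap\{e\in D(\omega)\})\leq\tfrac\epsilon2\bfp(H).
\]
Finally, $H$ is independent of the event $\{e\in\eta\}$, which has probability $\epsilon/2$. This proves (\ref{cond}).
\end{pf}

{\bf (C)} Let $W^\infty_p$ be the union of the infinite components of $W_p$. It is a factor in the sense of Section 2, and we denote its density by $\alpha(p)$. The following dichotomy is our substitute for property (T).

\begin{stmt}{Theorem 3.5}
Let $p\geq p_0$.

(i) If $\alpha(p)>0$, then $\alpha(p)\geq\exp(-32dL^2)$.

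(ii) If $\alpha(p)=0$, then $W_p\subseteq D_p$ almost surely, and $\varphi^Q_p(\gamma)\geq\varphi^S_{1-\epsilon}(\gamma)$ for all $\gamma\in\Gamma$.
\end{stmt}

\begin{pf}
(i) Write $W=W_p$. For finite $A\subseteq W$, put $\Delta(A)=|A|/2-\partial_W(A)$. Edge boundary is submodular, so
\[
\Delta(A\cup C)+\Delta(A\cap C)\geq\Delta(A)+\Delta(C).
\]
Call a finite set $C\subseteq W$ a \emph{core} if $\Delta(C)>\Delta(C')$ for every proper subset $C'$ of $C$. In particular, the empty set is a core.

If $C$ is a core and $A\subseteq W$ is finite, the displayed inequality gives $\Delta(A\cup C)\geq\Delta(A)$, with strict inequality unless $C\subseteq A$. Applying this twice shows that the union of two cores is a core. The components of a core are also cores, since $\Delta$ is additive on disjoint sets with no adjacencies between them. A non-empty core has $\Delta>0$, so it is blocked by 3.2 (ii).

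Let $M$ be the union of all cores. By $(**)$, applied to the linked cores, all components of $M$ are almost surely finite. Put $U=W\setminus M$. This is a factor. It is almost surely non-empty on the event that $W$ has an infinite component, so it has positive density.

We check the hypothesis of 2.1. Let $A\subseteq U$ be finite, and choose a core $C$ containing the finitely many edges of $M$ adjacent to $A$. Among the subsets of $A\cup C$ that maximize $\Delta$, let $C'$ be minimal under inclusion. Then $C'$ is a core, so $C'\subseteq M\cap(A\cup C)=C$. Hence $\Delta(A\cup C)\leq\Delta(C')\leq\Delta(C)$, and so
\[
|A|/2\leq\partial_W(A\cup C)-\partial_W(C)\leq\partial_U(A).
\]
The last inequality holds because every edge of $W\setminus(A\cup C)$ adjacent to $A$ lies in $U$.

By 2.1, the density of $U$ is at least $\exp(-32dL^2)$. The inequality just proved also shows that $U$ has no finite components. So $U\subseteq W^\infty_p$, and (i) follows.

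(ii) The inclusion follows from 3.3. Thus two points joined by a path of short edges outside $D_p$ lie in the same cluster of $\omega_p$. Now apply 3.4.
\end{pf}

\section{The uniqueness threshold}

{\bf (A)} We keep the notation of Section 3.

\begin{stmt}{Theorem 4.1}
Let $0<\epsilon\leq\frac12$ and let $Q$ satisfy {\rm(\ref{spread})}. Then there are $p^*\in[p_0,1)$, $s\in S$ and $\kappa>0$ such that:

(i) If $p_0\leq p\leq p^*$, then with $\bfp_p$-probability at least $\kappa$, the points $1$ and $s$ lie in two different infinite clusters. In particular, there are infinitely many infinite clusters, $\bfp_p$-a.s.

(ii) If $p>p^*$, then $\varphi^Q_p(\gamma)\geq\varphi^S_{1-\epsilon}(\gamma)$ for all $\gamma\in\Gamma$.

(iii) If $p>p^*$, then $\varphi^Q_p(s)\geq\varphi^Q_{p^*}(s)+\kappa$.
\end{stmt}

\begin{pf}
The function $\alpha$ is non-increasing, and $\alpha(1)=0$. We claim that it is left-continuous. A connection uses only finitely many edges, so $W_p=\bigcap_{p'<p}W_{p'}$. If $A$ is a finite component of $W_p$, only finitely many edges are adjacent to $A$. So $A$ is also a component of $W_{p'}$ for all $p'<p$ close enough to $p$. Therefore $W^\infty_p=\bigcap_{p'<p}W^\infty_{p'}$, which proves the claim.

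Next we show that $\alpha(p_0)>0$. There are at most $\Vert Q\Vert^n$ paths of length $n$ between two given points of $\g_Q$. Summing over self-avoiding paths, we get, for every $s\in S$,
\[
\varphi^Q_{p_0}(s)\leq\sum_{n\geq1}(p_0\Vert Q\Vert)^n=\tfrac13<1-\epsilon\leq\varphi^S_{1-\epsilon}(s).
\]
By 3.5 (ii), this rules out $\alpha(p_0)=0$.

Let $p^*=\sup\{p:\alpha(p)>0\}\geq p_0$. If $p^*>p_0$, then 3.5 (i) and left-continuity give $\alpha(p^*)\geq\exp(-32dL^2)$. So $\alpha(p^*)>0$ in every case, and $p^*<1$. For $p>p^*$ we have $\alpha(p)=0$, and (ii) follows from 3.5 (ii).

With positive probability $W_{p^*}$ has an infinite component, whereas by 3.4 the set $D_{p_0}$ almost surely has none. So some short edge belongs to $W_{p^*}\setminus D_{p_0}$ with positive probability. Write this edge as $e=\gamma\cdot e_s$, let $Y$ be the event that $e\in W_{p^*}\setminus D_{p_0}$, and put $\kappa=\mu(Y)$.

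If $p_0\leq p\leq p^*$, then $e\in W_p\setminus D_p$ on $Y$. By 3.3, the endpoints of $e$ then lie in two different infinite clusters of $\omega_p$. Translation invariance and \cite{NS} give (i).

If $p>p^*$, then $W_p\subseteq D_p\subseteq D_{p_0}$ almost surely. So, almost everywhere on $Y$, the endpoints of $e$ are connected in $\omega_p$ but not in $\omega_{p^*}$. Translation invariance gives (iii).
\end{pf}

\begin{stmt}{Corollary 4.2}
Suppose that $p_u(S)<1$. There is a constant $C$, depending only on $\Gamma$ and $S$, such that every generating set $Q$ with $\sigma(Q)\geq C$ has the following properties:

(i) Almost surely there are infinitely many infinite clusters at $p_u(Q)$.

(ii) There is $\kappa>0$ such that, for $p\geq p_0$, the condition
\[
\max_{s\in S}\bfp_p(1\text{ and }s\text{ lie in two different infinite clusters})<\kappa
\]
implies $\inf_\gamma\varphi^Q_p(\gamma)>0$.
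\end{stmt}

\begin{pf}
By 1.1 there is $0<\epsilon\leq\frac12$ with $\inf_\gamma\varphi^S_{1-\epsilon}(\gamma)>0$. Let $C$ be the right side of (\ref{spread}), and let $p^*,\kappa$ be given by 4.1.

For $p>p^*$, 4.1 (ii) gives $\inf_\gamma\varphi^Q_p(\gamma)>0$, so the infinite cluster is unique by 1.1. At $p^*$ there are infinitely many infinite clusters, so uniqueness fails at every $p\leq p^*$. Thus $p_u(Q)=p^*$, which proves (i). By 4.1 (i), the condition in (ii) forces $p>p^*$, which proves (ii).
\end{pf}

Part (ii) is a counterpart, for cluster relations, of the criterion for groups with property (T) in \cite[Corollary 5.4]{IKT}.

\medskip
{\bf (B)} We can now prove the results stated in the introduction. Recall that percolation on a Cayley graph of an amenable group has almost surely at most one infinite cluster, for every $p$ (Burton-Keane \cite{BK}, Gandolfi-Keane-Newman \cite{GKN}).

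\medskip
\begin{pf}[Proof of Theorem 1]
If (i) holds, then $\Gamma$ is non-amenable by the result just quoted. Also $p_u(Q)<1$, since there is only one cluster at $p=1$. The converse follows from 1.2 (i) and 4.2. For the last assertion, use the theorem of Babson-Benjamini \cite{BB} that $p_u<1$ for Cayley graphs of finitely presented groups with one end.
\end{pf}

\begin{pf}[Proof of Theorem 2]
The graph $\g_S$ is transitive, planar and non-amenable, and it has one end. By \cite{BS2}, any such graph has $p_u<1$ and a unique infinite cluster at $p_u$. Since $\Gamma$ is hyperbolic and non-amenable, the assertion about $Q_R$ follows from 1.2 (ii) and 4.2.
\end{pf}

\begin{pf}[Proof of Theorem 3]
If $\Gamma$ is non-amenable, use 1.2 (i) to choose $Q$ satisfying (\ref{spread}) with $\epsilon=\frac12$. By 4.1 (iii), the function $p\mapsto\varphi^Q_p(s)$ is discontinuous at $p^*$ for some $s\in S$.

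The other direction is the classical argument of Aizenman-Kesten-Newman \cite{AKN}. Left-continuity always holds, because $\omega_p=\bigcup_{p'<p}\omega_{p'}$. Suppose that $\Gamma$ is amenable and $p<1$. Almost surely no label equals $p$, and $\omega_p$ has at most one infinite cluster. If $1$ and $\gamma$ lie in different clusters of $\omega_p$, one of these clusters is therefore finite. It remains a cluster of $\omega_{p'}$ for all $p'>p$ close enough to $p$. This gives right-continuity.
\end{pf}

{\bf Remark 4.3}. Theorem 1 determines the groups that have infinitely many infinite clusters at $p_u$ for some generating set. By Theorem 2, the groups that have this property for every generating set form a strictly smaller class. We do not know how to characterize that class.

\begin{thebibliography}{AKN}

\bibitem[AKN]{AKN} M. Aizenman, H. Kesten and C.M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987), 505--531.

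\bibitem[BB]{BB} E. Babson and I. Benjamini, Cut sets and normed cohomology with applications to percolation, \emph{Proc. Amer. Math. Soc.} 127 (1999), 589--597.

\bibitem[BS1]{BS1} I. Benjamini and O. Schramm, Percolation beyond $\bbZ^d$, many questions and a few answers, \emph{Electron. Comm. Probab.} 1 (1996), 71--82.

\bibitem[BS2]{BS2} I. Benjamini and O. Schramm, Percolation in the hyperbolic plane, \emph{J. Amer. Math. Soc.} 14 (2001), 487--507.

\bibitem[BK]{BK} R.M. Burton and M. Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989), 501--505.

\bibitem[CI]{CI} I. Chifan and A. Ioana, Ergodic subequivalence relations induced by a Bernoulli action, \emph{Geom. Funct. Anal.} 20 (2010), 53--67.

\bibitem[F]{F} M. Fr\k{a}czyk, Infinitesimal containment and sparse factors of iid, preprint, 2025.

\bibitem[GT]{GT} D. Gaboriau and R. Tucker-Drob, Approximations of standard equivalence relations and Bernoulli percolation at $p_u$, \emph{C. R. Math. Acad. Sci. Paris} 354 (2016); arXiv:1509.00247.

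\bibitem[GKN]{GKN} A. Gandolfi, M.S. Keane and C.M. Newman, Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses, \emph{Probab. Theory Related Fields} 92 (1992), 511--527.

\bibitem[HJ]{HJ} O. H\"aggstr\"om and J. Jonasson, Uniqueness and non-uniqueness in percolation theory, \emph{Probab. Surv.} 3 (2006), 289--344.

\bibitem[H]{H} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \emph{C. R. Acad. Sci. Paris S\'er. I} 307 (1988), 771--774.

\bibitem[HP]{HP} T. Hutchcroft and M. Pan, Percolation at the uniqueness threshold via subgroup relativization, arXiv:2409.12283.

\bibitem[IKT]{IKT} A. Ioana, A.S. Kechris and T. Tsankov, Subequivalence relations and positive-definite functions, \emph{Groups Geom. Dyn.} 3 (2009); arXiv:0806.0430.

\bibitem[LSS]{LSS} T.M. Liggett, R.H. Schonmann and A.M. Stacey, Domination by product measures, \emph{Ann. Probab.} 25 (1997), 71--95.

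\bibitem[LS]{LS} R. Lyons and O. Schramm, Indistinguishability of percolation clusters, \emph{Ann. Probab.} 27 (1999), 1809--1836.

\bibitem[NS]{NS} C.M. Newman and L.S. Schulman, Infinite clusters in percolation models, \emph{J. Statist. Phys.} 26 (1981), 613--628.

\bibitem[O]{O} OpenAI, Nonuniqueness of percolation on nonamenable quasi-transitive graphs, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PS]{PS} I. Pak and T. Smirnova-Nagnibeda, On non-uniqueness of percolation on nonamenable Cayley graphs, \emph{C. R. Acad. Sci. Paris S\'er. I} 330 (2000), 495--500.

\bibitem[P]{P} Y. Peres, Percolation on nonamenable products at the uniqueness threshold, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36 (2000), 395--406.

\bibitem[PT]{PT} G. Pete and \'A. Tim\'ar, The free uniform spanning forest is disconnected in some virtually free groups, depending on the generator set, \emph{Ann. Probab.} 50 (2022).

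\bibitem[RS]{RS} G. Ray and Y. Spinka, Characterizations of amenability through stochastic domination and finitary codings, preprint, 2023.

\bibitem[S]{S} R.H. Schonmann, Percolation in $\infty+1$ dimensions at the uniqueness threshold, in: \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.

\bibitem[T]{T} A. Thom, A remark about the spectral radius, \emph{Int. Math. Res. Not.} (2015).

\bibitem[V]{V} B. Vir\'ag, Anchored expansion and random walk, \emph{Geom. Funct. Anal.} 10 (2000), 1588--1605.

\end{thebibliography}

\end{document}
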